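\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}

\title[Tree asymptotics of Ursell functions]{Tree asymptotics of Ursell functions in the critical Ising model above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nearest-neighbor Ising model on $\Z^d$, $d\geq5$, at its critical point. We prove that on large scales every Ursell function is asymptotic to the sum of the tree diagrams of a quartic interaction, with one positive coupling constant common to all orders. As an application, we show that the magnetization produced by a slowly varying field obeys the Landau--Ginzburg equation. The proof rests on the monotonicity of Ursell functions, which makes the model in an imaginary field a positive expansion.
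\end{abstract}

\maketitle

\section{Introduction}
\subsection{Asymptotics of Ursell functions}
Fix $d\geq5$. Let $\langle\cdot\rangle$ be the zero-field Gibbs state of the nearest-neighbor Ising model on $\Z^d$ at the critical inverse temperature $\beta_c$. Its \textit{Ursell functions} are the joint cumulants
\begin{equation}
u_n(x_1,\dots,x_n):=\frac{\partial^n}{\partial t_1\cdots\partial t_n}\ln\Big\langle\exp\Big[\sum_{j=1}^n t_j\sigma_{x_j}\Big]\Big\rangle\Big|_{t_1=\dots=t_n=0}.
\end{equation}
Those of odd order vanish. The two-point function $G_{xy}:=u_2(x,y)$ satisfies
\begin{equation}\label{eq:G}
c\,\Gamma_{xy}\leq G_{xy}\leq C\,\Gamma_{xy},\qquad \Gamma_{xy}=\Gamma(x-y):=(1+|x-y|)^{2-d}.
\end{equation}
The upper bound is the infrared bound \cite{FSS76,MMS77}, and the lower bound is due to Duminil-Copin and Panis \cite{DP25}.

Aizenman \cite{Aiz82} and Fr\"ohlich \cite{Fro82} proved that the scaling limits of this model are Gaussian. Aizenman's proof goes through the tree diagram bound
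\begin{equation}\label{eq:Aiz}
|u_4(x_1,x_2,x_3,x_4)|\leq 2\sum_{w\in\Z^d}G_{x_1w}G_{x_2w}G_{x_3w}G_{x_4w}.
\end{equation}
Gaussianity says that the higher Ursell functions are small, but it does not say what they are. Landau--Ginzburg theory predicts that \eqref{eq:Aiz} becomes an asymptotic equality once $2$ is replaced by a renormalized coupling constant, and that this one constant determines the Ursell functions of every order. We will prove this prediction.

Consider the trees with $2k$ leaves labelled $1,\dots,2k$ and $k-1$ unlabelled internal vertices of degree four. Place leaf $j$ at $x_j$, give each edge a factor $G$, and sum over the positions in $\Z^d$ of the internal vertices. Let $\cT_{2k}(x_1,\dots,x_{2k})$ be the sum of the result over all such trees. Thus $\cT_2=G$, $\cT_4$ is the sum in \eqref{eq:Aiz}, and $\cT_6$ has ten terms. Put $B_L:=[-L,L]^d\cap\Z^d$. By \eqref{eq:G}, the sum of $\cT_{2k}$ over $B_L^{2k}$ is of order $L^{d-4+6k}$.

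\begin{theorem}\label{thm:tree}
Let $d\geq5$. There is $\lambda=\lambda(d)\in(0,\infty)$ such that for every $k\in\mathbb{N}$, as $L\to\infty$,
\begin{equation}\label{eq:tree}
\sum_{x_1,\dots,x_{2k}\in B_L}\big[u_{2k}-(-\lambda)^{k-1}\cT_{2k}\big](x_1,\dots,x_{2k})\prod_{j=1}^{2k}f_j(x_j)=o\big(L^{d-4+6k}\big),
\end{equation}
uniformly over all functions $f_1,\dots,f_{2k}:B_L\to[-1,1]$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:tree} identifies the scaling limit of each Ursell function as a measure. We do not claim asymptotics that are pointwise in all $2k$ arguments, although \eqref{eq:resolvent} below is pointwise in two of them.
\end{remark}

\subsection{The Landau--Ginzburg equation}
For a finitely supported field $h$, write $h\cdot\sigma:=\sum_xh_x\sigma_x$ and
\begin{equation}
M_x(h):=\frac{\langle\sigma_xe^{h\cdot\sigma}\rangle}{\langle e^{h\cdot\sigma}\rangle}.
\end{equation}
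A field spread over $B_L$ first produces a nonlinear response when its strength is $L^{-3}$. The magnetization then has the size of
\begin{equation}
\mu(x):=L^{-1}(1+|x|/L)^{2-d}.
\end{equation}
The Lee--Yang theorem lets us sum the trees in this regime, also when their series diverges.

\begin{theorem}\label{thm:LG}
Let $d\geq5$, let $\lambda$ be as in Theorem \ref{thm:tree}, and let $K>0$. Uniformly in $x\in\Z^d$ and in fields $0\leq h\leq KL^{-3}1_{B_L}$, we have $0\leq M_x(h)\leq C_K\mu(x)$ and, as $L\to\infty$,
\begin{equation}\label{eq:LG}
M_x(h)=\sum_{y\in\Z^d}G_{xy}\Big[h_y-\frac{\lambda}{6}M_y(h)^3\Big]+o(\mu(x)).
\end{equation}
\end{theorem}

Equation \eqref{eq:LG} becomes a differential equation whenever
\begin{equation}\label{eq:Sakai}
G_{0x}\sim a|x|^{2-d}\quad\text{as }|x|\to\infty
\end{equation}
for some $a>0$. Sakai \cite{Sak07,Sak22} proved \eqref{eq:Sakai} for all sufficiently large $d$. Theorems \ref{thm:tree} and \ref{thm:LG} do not use it.

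\begin{corollary}\label{cor:LG}
Assume \eqref{eq:Sakai} and put $\kappa^{-1}:=a(d-2)|\mathbb{S}^{d-1}|$. Let $f\geq0$ be continuous and supported in $[-1,1]^d$, and let $h_x:=L^{-3}f(x/L)$. Then $LM_{\lfloor Ly\rfloor}(h)$ converges, uniformly in $y\in\R^d$, to the unique solution of
\begin{equation}\label{eq:PDE}
-\kappa\nabla^2\varphi+\frac{\lambda}{6}\varphi^3=f
\end{equation}
that vanishes at infinity. Moreover,
\begin{equation}\label{eq:var}
\lim_{L\to\infty}L^{4-d}\ln\langle e^{h\cdot\sigma}\rangle=\max_{\varphi}\int_{\R^d}\Big[f\varphi-\frac{\kappa}{2}|\nabla\varphi|^2-\frac{\lambda}{24}\varphi^4\Big].
\end{equation}
\end{corollary}

\begin{remark}
Earlier work on nonlinear response in dimensions $d\geq5$ gives estimates up to constants. Aizenman and Graham \cite{AG83} and Aizenman and Fern\'andez \cite{AF86} obtained the mean-field exponents, and Liu, Panis and Slade \cite{LPS24} proved that the renormalized coupling on the torus does not vanish. See \cite{DMPS26} for a recent general approach to mean-field bounds. The closest exact result is the theorem of Panis \cite{Pan24} that $(\beta_c-\beta)\chi(\beta)$ converges as $\beta\uparrow\beta_c$, where $\chi$ is the susceptibility. To our knowledge, no asymptotic formula was known for the critical $u_4$. For percolation, tree bounds go back to Aizenman and Newman \cite{AN84}, and the high-dimensional $k$-point function is treated in \cite{BH26}.
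\end{remark}

\begin{remark}
Our starting point is the theorem of Camia, Jiang and Newman \cite{CJN23} that $(-1)^{k-1}u_{2k}$ increases in every coupling, which strengthens Shlosman's sign theorem \cite{Shl86}. Its proof is given in the erratum \cite{CJN26}, from which we also take the cluster formula \eqref{eq:cluster}. We use the mixing property of random currents due to Aizenman and Duminil-Copin \cite{AD21}, and we follow \cite{Pan24} in combining it with a localization of connection events. The identity \eqref{eq:square} and the local expansion of Section \ref{sec:local} appear to be new.
\end{remark}

The corollary takes only a few lines, so we deduce it now.

\begin{proof}[Proof of Corollary \ref{cor:LG}]
Let $\varphi_L(y):=LM_{\lfloor Ly\rfloor}(h)$. By Theorem \ref{thm:LG} and \eqref{eq:Sakai}, $0\leq\varphi_L(y)\leq C(1+|y|)^{2-d}$ and
\[
\varphi_L=a|\cdot|^{2-d}*\Big(f-\frac{\lambda}{6}\varphi_L^3\Big)+o(1)
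\]
uniformly. These convolutions are equicontinuous. Hence every subsequence of $(\varphi_L)$ has a further subsequence that converges uniformly to a weak solution of \eqref{eq:PDE} vanishing at infinity. The difference of two such solutions is subharmonic where it is positive, so the solution is unique. Call it $\varphi[f]$. It maximizes the strictly concave functional in \eqref{eq:var}. Finally, $\ln\langle e^{h\cdot\sigma}\rangle=\int_0^1\sum_xh_xM_x(zh)\,dz$, so the limit in \eqref{eq:var} equals $\int_0^1\int f\varphi[zf]\,dz$. This is the right side of \eqref{eq:var}, because the derivative in $z$ of the maximum for $zf$ is $\int f\varphi[zf]$.
\end{proof}

In Section \ref{sec:rcr}, we write the covariance in an imaginary field as an average of $e^{2\Delta_A}$, where $A$ is a random current cluster and $\Delta_A\geq0$ is the change in free energy when $A$ is removed. Monotonicity then gives tree bounds of all orders at once. In Section \ref{sec:local}, we show that each point of $A$ contributes to $\Delta_A$, on average, a constant times the square of the local magnetization. This yields a closed differential equation for the covariance. In Section \ref{sec:proofmain}, we integrate the equation, show that the constant is positive, and continue the result to real fields.

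\section{Random currents in an imaginary field}\label{sec:rcr}
Constants $c,C>0$ depend only on $d$, unless a subscript says otherwise. Kernels act on functions as matrices. Let $\cH_L$ be the set of fields with $0\leq h\leq L^{-3}1_{B_L}$. For $d\geq5$ and $h\in\cH_L$ we have the elementary bounds
\begin{gather}
\Gamma_{xa}\Gamma_{ay}\leq C\Gamma_{xy}(\Gamma_{xa}+\Gamma_{ay}),\label{eq:3G}\\
\sum_a\Gamma_{xa}\Gamma_{ay}\leq C(1+|x-y|)^{4-d},\qquad\sum_a\Gamma_{xa}^2\Gamma_{ay}\leq C\Gamma_{xy},\label{eq:conv}\\
\Gamma h\leq C\mu,\qquad\Gamma\mu^3\leq C\mu,\qquad\Gamma\mu\leq CL,\qquad\sum_a\Gamma_{xa}\mu(a)\Gamma_{ay}\leq CL\Gamma_{xy}.\label{eq:mu}
\end{gather}
The last one follows from the one before it and \eqref{eq:3G}.

\subsection{Positive series}
A \textit{system} is a family $s=(s_e)$ of numbers in $[0,1]$, indexed by the edges of $\Z^d$. Let $\langle\cdot\rangle^s$ be the limit of the free boundary measures with couplings $J_e=\beta_cs_e$. The superscript $s$ is omitted when $s\equiv1$, and in formulas that hold for every system. With $\partial_x:=\partial/\partial h_x$, define
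\begin{gather*}
\Phi(h):=-\ln\langle e^{ih\cdot\sigma}\rangle,\qquad H_e:=\partial\Phi/\partial J_e,\\
m_x:=\partial_x\Phi,\qquad S_{xy}:=\partial_x\partial_y\Phi,\qquad T_{xyz}:=\partial_x\partial_y\partial_z\Phi.
\end{gather*}
In the field $ih$, the magnetization is $im_x$ and the covariance is $S_{xy}$. Write $F\preceq F'$ if every Taylor coefficient of $F'-F$ at $h=0$ is nonnegative.

We use the following result of \cite{CJN23,CJN26}: on any finite graph with ferromagnetic pair interactions, and for any vertices, not necessarily distinct, $(-1)^{k-1}u_{2k}$ is nonnegative and is nondecreasing in each coupling. This passes to infinite volume. It says that $\Phi\succeq0$ and $H_e\succeq0$. Direct differentiation gives, for $e=uv$,
\begin{equation}\label{eq:H}
H_e=m_um_v-(S_{uv}-G_{uv}),\qquad\text{and hence}\qquad 0\preceq H_e\preceq m_um_v.
\end{equation}

Fix a finitely supported $h\geq0$. \emph{From now on all these functions are evaluated at $th$, and a dot denotes the derivative in $t$.} By the Lee--Yang theorem \cite{LY52} and Hurwitz's theorem, the even entire function $t\mapsto\langle e^{ith\cdot\sigma}\rangle$ has only real zeros. Let $t^*$ be the first positive one when $s\equiv1$. For $0\leq t<t^*$ our series in $t$ converge, and $\Phi,m,S,T$ are nonnegative and nondecreasing in $t$ and $s$.

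For a finite set $A$, a superscript $A$ refers to the model with the vertices of $A$ deleted. In particular, $m^A_z=0$ for $z\in A$. Put
\begin{equation}
\Delta_A:=\Phi-\Phi^A,\qquad D_A(z):=\partial_z\Delta_A=m_z-m_z^A.
\end{equation}
Let $s[A,\tau]$ be obtained from $s$ by multiplying $s_e$ by $\tau$ on each edge that meets $A$. Then
\begin{equation}\label{eq:Delta}
\Delta^s_A=-\sum_{a\in A}\ln\cos(th_a)+\sum_{e\cap A\neq\emptyset}J_e\int_0^1H_e^{s[A,\tau]}\,d\tau.
\end{equation}
Thus $0\preceq\Delta_A\preceq\Phi$.

\subsection{Two cluster identities}
A \textit{current} $\n$ assigns a nonnegative integer to each edge and has weight $\prod_eJ_e^{\n_e}/\n_e!$. Its source set $\partial\n$ consists of the vertices of odd total degree. Let $\bP^{xy}$ be the normalized measure on currents with sources $\{x\}\triangle\{y\}$, and let $\bP^{xy,x'y'}$ be the product law of a pair $(\n_1,\n_2)$. Connections refer to the edges on which $\n_1+\n_2>0$.

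The \textit{switching lemma} \cite{Aiz82,ADS15} says the following. Let $\n_1$ live on a finite graph and $\n_2$ on a subgraph, and let $F$ be a function of $\n_1+\n_2$. Then the weighted sum of $F\,1[x\leftrightarrow y\text{ in the subgraph}]$ over pairs with given sources does not change when $\{x\}\triangle\{y\}$ is added, modulo $2$, to both source sets.

Under $\bP^{xy,\emptyset}$ or $\bP^{wx,wy}$, let $A$ be the cluster of $x$. It contains all the sources. By switching,
\begin{equation}\label{eq:switch}
G_{xy}\bE^{xy,\emptyset}[F\,1_{w\in A}]=G_{xw}G_{wy}\bE^{wx,wy}[F].
\end{equation}
By \eqref{eq:conv}, for fixed $x,y$ the cluster $A$ is tight as the volume grows. Our identities and inequalities for currents are proved in finite boxes and therefore pass to $\Z^d$. Proposition A.3 of \cite{AD21} states that
\[
G_{xy}\bP^{xy,\emptyset}[w,a\in A]\leq G_{xw}G_{wa}G_{ay}+G_{xa}G_{aw}G_{wy}.
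\]
Together with \eqref{eq:G}, \eqref{eq:3G} and \eqref{eq:switch}, it gives
\begin{equation}\label{eq:hit}
\bP^{wx,wy}[a\in A]\leq C(\Gamma_{aw}+\Gamma_{ax}+\Gamma_{ay}).
\end{equation}
Here $y=w$ is allowed, in which case the measure is $\bP^{wx,\emptyset}$.

\begin{lemma}\label{lem:cluster}
In every system, for $0\leq t<t^*$ and all $x,y,w$,
\begin{align}
S_{xy}&=G_{xy}\bE^{xy,\emptyset}\big[e^{2\Delta_A}\big],\label{eq:cluster}\\
S_{xw}S_{wy}&=G_{xy}\bE^{xy,\emptyset}\big[e^{2\Delta_A}\big(1_{w\in A}+D_A(w)^2\big)\big].\label{eq:square}
\end{align}
\end{lemma}
\begin{proof}
Work in a box $\Lambda$. For $U\subset\Lambda$, let $Z_U$ be $2^{-|U|}$ times the partition function on $U$ in the imaginary field, and let $Z:=Z_\Lambda$. For a positive real field, represented by edges to a ghost vertex, switching shows that $Z^2\langle\sigma_x;\sigma_y\rangle$ is the weight of the pairs with sources $\{x\}\triangle\{y\}$ and $\emptyset$ in which $x$ is not connected to the ghost. Condition on the cluster of $x$ and continue analytically in the field. We obtain the identity of entire functions
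\begin{equation}\label{eq:SOS}
\partial_xZ\,\partial_yZ-Z\,\partial_x\partial_yZ=\sum_{A\ni x,y}W(A)Z_{\Lambda\setminus A}^2,
\end{equation}
where $W(A)$ does not depend on the field. In zero field, the term $A$ on the right equals $Z^2G_{xy}$ times the probability that the cluster is $A$. Dividing \eqref{eq:SOS} by $Z^2$ gives \eqref{eq:cluster}.

Now increase the field at $w$ from $ith_w$ to $i(th_w+\varepsilon)$. This multiplies $Z$ by $\cos\varepsilon-m_w\sin\varepsilon$. It multiplies $Z_{\Lambda\setminus A}$ by $\cos\varepsilon-m_w^A\sin\varepsilon$ if $w\notin A$, and by $1$ if $w\in A$. Choose $\varepsilon$ with $\cot\varepsilon=m_w$. The new partition function vanishes, and its derivative $\partial_x$ is $-ZS_{xw}\sin\varepsilon$. So \eqref{eq:SOS}, at the new field and divided by $\sin^2\varepsilon=(1+m_w^2)^{-1}$, reads
\[
Z^2S_{xw}S_{wy}=\sum_{A\ni w}W(A)Z_{\Lambda\setminus A}^2(1+m_w^2)+\sum_{A\not\ni w}W(A)Z_{\Lambda\setminus A}^2(m_w-m_w^A)^2.
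\]
This is \eqref{eq:square}. Both identities pass to $\Z^d$ by bounded convergence, since $\Delta_A\preceq\Phi$.
\end{proof}

The sum of squares \eqref{eq:SOS} resembles the Heilmann--Lieb identity for matchings \cite{HL72}. Differentiating \eqref{eq:cluster} gives
\begin{equation}\label{eq:diff}
T_{xyz}=2G_{xy}\bE^{xy,\emptyset}\big[e^{2\Delta_A}D_A(z)\big],\qquad\dot S_{xy}=2G_{xy}\bE^{xy,\emptyset}\big[e^{2\Delta_A}\dot\Delta_A\big].
\end{equation}
By \eqref{eq:switch} and \eqref{eq:square},
\begin{equation}\label{eq:Q}
Q_{xwy}:=G_{xy}\bE^{xy,\emptyset}\big[e^{2\Delta_A}1_{w\in A}\big]=G_{xw}G_{wy}\bE^{wx,wy}\big[e^{2\Delta_A}\big]\leq S_{xw}S_{wy}.
\end{equation}

\subsection{Tree bounds}
\begin{lemma}\label{lem:bounds}
There is $t_0=t_0(d)>0$ such that $t^*>2t_0$ for all $L\geq1$ and $h\in\cH_L$. For $0\leq t\leq2t_0$, in every system,
\begin{gather*}
m_x\leq C\mu(x),\qquad S_{xy}\leq C\Gamma_{xy},\qquad S_{xy}-G_{xy}\leq CL^{-2},\qquad H_{uv}\leq C\mu(u)^2,\\
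\Delta_A\leq C\sum_{a\in A}\mu(a)^2,\qquad D_A(z)\leq C\sum_{a\in A}\mu(a)\Gamma_{az},\qquad T_{xyz}\leq C\sum_a\mu(a)\Gamma_{xa}\Gamma_{ya}\Gamma_{za}.
\end{gather*}
\end{lemma}
\begin{proof}
Take $s\equiv1$ and $t<\min(1,t^*)$, and let $N(t):=\sup_{x,y}S_{xy}/G_{xy}$. By \eqref{eq:cluster} and $0\preceq\Delta_A\preceq\Phi$, the function $N$ is finite, continuous and nondecreasing, and $N(0)=1$. Since $\dot m=Sh$, both $\dot m$ and $m$ are at most $CN\mu$. By \eqref{eq:H} and \eqref{eq:Delta}, $\dot\Delta_A\leq CN^2\sum_{a\in A}\mu(a)^2$. Then \eqref{eq:diff}, \eqref{eq:Q} and \eqref{eq:mu} give
\begin{equation}\label{eq:Sdot}
\dot S_{xy}\leq CN^2\sum_a\mu(a)^2S_{xa}S_{ay}\leq CN^4G_{xy}.
\end{equation}
Hence $N(t)\leq1+CtN(t)^4$. By continuity, $N\leq2$ as long as $t<\min(3t_0,t^*)$, for a small $t_0$ depending only on $d$. On this interval $\dot\Phi=\sum_xh_xm_x$ is bounded. As $\Phi$ diverges at $t^*$, it follows that $t^*\geq3t_0$.

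We now have the bounds on $m$ and $S$. The bound on $S-G$ follows from the first inequality in \eqref{eq:Sdot} and from \eqref{eq:conv}. All three extend to every system by monotonicity. The bounds on $H$, $\Delta_A$ and $D_A$ follow from \eqref{eq:H}, \eqref{eq:Delta} and $\partial_zH_{uv}\leq m_uS_{vz}+m_vS_{uz}$. Inserting the bound on $D_A$ in \eqref{eq:diff} and using \eqref{eq:Q} gives the bound on $T$.
\end{proof}

\emph{Henceforth $h\in\cH_L$ and $0\leq t\leq t_0$.} If a series in $t$ has nonnegative coefficients, its derivative on $[0,t_0]$ is at most $C$ times its value at $2t_0$. So the bounds of Lemma \ref{lem:bounds} also hold for the $t$-derivatives. Since $\Delta_A$ starts at order $t^2$, we have $2\Delta_A(th)\leq\Delta_A(2th)$. Using \eqref{eq:Q} at $2t$, we get
\begin{equation}\label{eq:L2}
\bE^{wx,wy}\big[e^{4\Delta_A}\big]\leq C\qquad\text{for all }w,x,y.
\end{equation}

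The next lemma says that $H_e$ is insensitive to distant couplings. The derivative in it has no sign, but it is a difference of two monotone terms.

\begin{lemma}\label{lem:second}
In every system, for all edges $e=uv$ and $e'=u'v'$,
\[
\big|\partial H_e/\partial J_{e'}\big|+\big|\partial\dot H_e/\partial J_{e'}\big|\leq CL^{-2}\Gamma_{uu'}.
\]
\end{lemma}
\begin{proof}
We differentiate the two terms in \eqref{eq:H} separately. First,
\[
0\preceq\partial m_u/\partial J_{e'}=\partial_uH_{e'}\preceq S_{uu'}m_{v'}+S_{uv'}m_{u'},
\]
and likewise for $m_v$. So the derivative of $m_um_v$ is dominated by a series whose value at $2t_0$ is at most $CL^{-2}\Gamma_{uu'}$. Second, the derivative of $S_{uv}-G_{uv}$ is the nonconstant part of $\partial_u\partial_vH_{e'}$. Its coefficients are nonnegative, and are bounded by those of the nonconstant part of
\[
S_{uu'}S_{vv'}+S_{uv'}S_{vu'}+T_{uvu'}m_{v'}+T_{uvv'}m_{u'}.
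\]
By Lemma \ref{lem:bounds} and \eqref{eq:conv}, the value of that part at $2t_0$ is also at most $CL^{-2}\Gamma_{uu'}$.
\end{proof}

\section{A local expansion}\label{sec:local}
The aim of this section is the following closed equation for $S$. All error terms below are uniform in $t\in[0,t_0]$ and in $h$.

\begin{proposition}\label{prop:main}
There is a constant $\lambda\in[0,\infty)$ such that, as $L\to\infty$ and uniformly in $x,y\in\Z^d$,
\begin{equation}\label{eq:main}
\dot S_{xy}=\lambda\sum_wS_{xw}\,m_w\dot m_w\,S_{wy}+o(\Gamma_{xy}).
\end{equation}
\end{proposition}

The first subsection shows that the cluster near a given point is determined locally, and that it is asymptotically independent of $\Delta_A$. The second computes the effect of a local change of couplings. The third puts the two together.

In Lemmas \ref{lem:loc}--\ref{lem:ope} the given point is the origin. There we allow $h$ to be any translate of an element of $\cH_L$, and we use Lemma \ref{lem:bounds} only with $\mu$ replaced by $L^{-1}$.

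\subsection{Localization and decoupling}
Let $A_r$ be the cluster of $0$ formed with the edges inside $B_r$, and put
\begin{equation}
W_r:=\sum_{a\in A\setminus A_r}\Gamma(a).
\end{equation}

\begin{lemma}\label{lem:loc}
We have
\[
\lim_{r\to\infty}\limsup_{|x|\to\infty}\bE^{0x,\emptyset}[W_r]=0,\qquad\lim_{r\to\infty}\limsup_{|x|,|y|,|x-y|\to\infty}\bE^{0x,0y}[W_r]=0.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:hit} and \eqref{eq:conv}, the points with $|a|>R$ contribute at most $CR^{4-d}$ to either $\limsup$. So it is enough to show, for fixed $a$, that the probability of $\mathcal B:=\{a\in A\setminus A_r\}$ tends to $0$ in the stated order of limits.

Let $\cK$ be the cluster of $0$ in a single current with law $\bP^{0a}$. By \eqref{eq:switch}, $\bP^{0a}[b\in\cK]\leq C_a\Gamma(b)^2$. This is summable in $b$, so $\varepsilon_r:=\bP^{0a}[\cK\not\subset B_r]\to0$.

For the first measure, switch the pair $\{0,a\}$. Then $\n_2$ has sources $0$ and $a$, and on $\mathcal B$ its cluster $\cK$ leaves $B_r$. Hence $G_{0x}\bP^{0x,\emptyset}[\mathcal B]\leq G_{ax}G_{0a}\varepsilon_r$, which suffices.

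For the second measure, $a\leftrightarrow y$ on $\mathcal B$, so we may switch the pair $\{a,y\}$. Again $\n_2$ has sources $0$ and $a$, and $\cK$ leaves $B_r$. Given $\cK$, the rest of $\n_2$ is a sourceless current on $\cK^c$. Since $y\leftrightarrow a$, either $y\in\cK$, or $y$ is connected in $\cK^c$ to a neighbor $b$ of $\cK$. In the first case put $b:=y$. Switching $\{y,b\}$ in $\cK^c$ and using the Griffiths inequality, we bound the conditional weight for a given $b$ by $G_{yb}\langle\sigma_0\sigma_a\sigma_x\sigma_b\rangle$. As $u_4\leq0$, this is at most $C_a\Gamma_{yb}(\Gamma_{xb}+\Gamma(x))$. Therefore
\[
\bP^{0x,0y}[\mathcal B]\leq C_a\sum_b\min\{\varepsilon_r,\Gamma(b)^2\}\,\frac{\Gamma_{yb}(\Gamma_{xb}+\Gamma(x))}{\Gamma(x)\Gamma(y)}.
\]
The terms with $|b|\leq R$ contribute at most $C_{a,R}\,\varepsilon_r$. By \eqref{eq:3G}, every term is at most $C_a(\Gamma(b)+\Gamma_{xb})(\Gamma(b)+\Gamma_{yb})$. So by \eqref{eq:conv}, those with $|b|>R$ contribute at most $C_aR^{4-d}$ to the $\limsup$. Let $r\to\infty$ and then $R\to\infty$.
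\end{proof}

We need the mixing property of critical currents from \cite{AD21}, in the form given in Section 2 of \cite{Pan24}. For every $n$ and $\varepsilon>0$ there is $N\geq n$ with the following property. Let $\psi$ and $F$ be functions of $(\n_1,\n_2)$ with values in $[0,1]$, where $\psi$ depends only on edges inside $B_n$ and $F$ only on edges outside $B_N$. Then for all $u,u'\in B_n$ and $x,y,x',y'\notin B_N$,
\begin{equation}\label{eq:mix}
\begin{split}
\big|\bE^{ux,\emptyset}[\psi F]-\bE^{ux',\emptyset}[\psi]\,\bE^{u'x,\emptyset}[F]\big|&\leq\varepsilon,\\
\big|\bE^{ux,uy}[\psi F]-\bE^{ux',uy'}[\psi]\,\bE^{ux,uy}[F]\big|&\leq\varepsilon.
\end{split}
\end{equation}
In particular, taking $F=1$, the expectation of $\psi$ converges as the far sources tend to infinity.

\begin{lemma}\label{lem:dec}
Let $\psi$ be a bounded function of the currents on finitely many edges, and let $u\in\Z^d$. There are constants $\nu_u(\psi)$ and $\nu(\psi)$ such that, as $L,|x|,|y|\to\infty$,
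\begin{align}
G_{ux}\bE^{ux,\emptyset}\big[\psi e^{2\Delta_A}\big]&=\nu_u(\psi)S_{0x}+o(\Gamma(x)),\label{eq:dec1}\\
\bE^{0x,0y}\big[\psi e^{2\Delta_A}\big]&=\nu(\psi)\bE^{0x,0y}\big[e^{2\Delta_A}\big]+o(1).\label{eq:dec2}
\end{align}
\end{lemma}
\begin{proof}
Take $N>|u|$, and let $A'\supset A$ be the union of the clusters of the vertices of $B_{N+1}$. It is determined by the edges with both endpoints outside $B_N$. A cluster other than $A$ contains no source. Conditioning on that cluster and using the Griffiths inequality, we get, under each of the measures in the lemma,
\[
\bP[a\leftrightarrow b,\ b\notin A]\leq\bP^{\emptyset,\emptyset}[a\leftrightarrow b]=G_{ab}^2.
\]
Hence $\bE|A'\setminus A|\leq C_N$. The difference $\Delta_{A'}-\Delta_A$ is the cost of removing $A'\setminus A$ once $A$ has been deleted, so Lemma \ref{lem:bounds} gives $\bE|\Delta_{A'}-\Delta_A|\leq C_NL^{-2}$. With \eqref{eq:L2}, this shows that $F:=\min\{e^{2\Delta_{A'}},R\}$ satisfies
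\[
\bE\big|e^{2\Delta_A}-F\big|\leq C/R+C_NRL^{-2}.
\]
Apply \eqref{eq:mix} to $F/R$, choosing first $R$, then $N$, and then $L,|x|,|y|$ large. This gives \eqref{eq:dec2}. It also shows that $\bE^{ux,\emptyset}[\psi e^{2\Delta_A}]$ is a constant times $\bE^{0x,\emptyset}[e^{2\Delta_A}]=S_{0x}/G_{0x}$, up to $o(1)$.

It remains to see that $G_{ux}/G_{0x}$ converges as $|x|\to\infty$. By following a path from $0$ to $u$, we may assume that $u$ is a neighbor of $0$. Changing the parity of $\n_{0u}$ shows that $G_{ux}/G_{0x}=\bE^{0x}[\psi']$, where $\psi'$ equals $\tanh\beta_c$ if $\n_{0u}$ is even and $\coth\beta_c$ if it is odd. This converges by \eqref{eq:mix}.
\end{proof}

\subsection{Local changes of the couplings}
Call a system \textit{local} if $s_e=1$ for all but finitely many edges.

\begin{lemma}\label{lem:ope}
Let $s$ be local, let $v\in\Z^d$, and let $e$ be an edge containing $0$. There are constants $\vartheta(s,v)$ and $\theta(s,e)$ such that, as $L\to\infty$,
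\begin{align}
m^s_v&=\vartheta(s,v)\,m_0+o(L^{-1}),\label{eq:one}\\
\dot H^s_e&=\theta(s,e)\,m_0\dot m_0+o(L^{-2}).\label{eq:two}
\end{align}
\end{lemma}
\begin{proof}
Let $\pi_s:=\prod_{e'}s_{e'}^{(\n_1+\n_2)_{e'}}$, normalized to have mean one under $\bP^{\emptyset,\emptyset}$. It is a bounded local function. The unnormalized measure $G^s_{vz}\bP^{s;vz,\emptyset}$ of the system $s$ equals $\pi_s\,G_{vz}\bP^{vz,\emptyset}$. Both $\Phi-\Phi^s$ and $\Phi^A-\Phi^{s,A}$ lie in $[0,C_sL^{-2}]$, so
\begin{equation}\label{eq:Ds}
|\Delta_A^s-\Delta_A|\leq C_sL^{-2}.
\end{equation}
Thus \eqref{eq:cluster} and \eqref{eq:dec1} give $S^s_{vz}=\nu_v(\pi_s)S_{0z}+o(\Gamma(z))$ as $L,|z|\to\infty$. Multiply by $h_z$ and sum. We have $\sum_zh_z\Gamma(z)\leq CL^{-1}$, and any fixed finite set of $z$ contributes $O(L^{-3})$. So $\dot m^s_v=\nu_v(\pi_s)\dot m_0+o(L^{-1})$. Integrating in $t$ proves \eqref{eq:one}.

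Now let $e=\{0,v\}$. By \eqref{eq:H}, in any system,
\[
\partial_zH_e=\big(S_{0z}m_v-\tfrac12T_{0zv}\big)+\big(S_{vz}m_0-\tfrac12T_{vz0}\big).
\]
We treat the first bracket. The second is handled in the same way, with clusters centered at $v$. By \eqref{eq:cluster} and \eqref{eq:diff}, the first bracket in the system $s$ equals
\begin{equation}\label{eq:bracket}
G_{0z}\bE^{0z,\emptyset}\big[\pi_s\,e^{2\Delta^s_A}\,m_v^{s,A}\big].
\end{equation}
The bounds on $m$ and $D$ in Lemma \ref{lem:bounds} give
\[
0\leq m_v^{s,A_r}-m_v^{s,A}\leq CL^{-1}\min\{1,W_r\}.
\]
By the Cauchy--Schwarz inequality, \eqref{eq:L2}, \eqref{eq:Ds} and Lemma \ref{lem:loc}, replacing $m_v^{s,A}$ by $m_v^{s,A_r}$ changes \eqref{eq:bracket} by at most $(\delta_r+o(1))L^{-1}\Gamma(z)$, where $\delta_r\to0$ as $r\to\infty$.

The set $A_r$ takes finitely many values. If it contains $v$, then $m_v^{s,A_r}=0$. Otherwise $m_v^{s,A_r}$ is the magnetization in the local system $s[A_r,0]$. So \eqref{eq:one} gives $m_v^{s,A_r}=\psi_rm_0+o(L^{-1})$ for a bounded local function $\psi_r$. Apply \eqref{eq:Ds} and \eqref{eq:dec1} to $\pi_s\psi_r$, add the second bracket, and sum against $h_z$. We obtain constants $\theta_r$ such that
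\begin{equation}\label{eq:cauchy}
\big|\dot H^s_e-\theta_rm_0\dot m_0\big|\leq(C\delta_r+o(1))L^{-2}.
\end{equation}
For $h=L^{-3}1_{B_L}$ and $t=t_0$, we have $m_0\dot m_0\geq t_0(Gh)_0^2\geq cL^{-2}$. So \eqref{eq:cauchy} forces $(\theta_r)$ to be a Cauchy sequence, and its limit satisfies \eqref{eq:two}.
\end{proof}

\subsection{The cost of removing the cluster}
\begin{proof}[Proof of Proposition \ref{prop:main}]
By \eqref{eq:Delta} with $s\equiv1$, we have $\dot\Delta_A=\sum_{w\in A}Y_w(A)$, where
\[
Y_w(A):=h_w\tan(th_w)+\beta_c\sum_{e\ni w}\frac{1}{|e\cap A|}\int_0^1\dot H_e^{1[A,\tau]}\,d\tau\in[0,C\mu(w)^2].
\]
Then \eqref{eq:diff} and \eqref{eq:switch} give
\begin{equation}\label{eq:SY}
\dot S_{xy}=2\sum_wG_{xw}G_{wy}\bE^{wx,wy}\big[e^{2\Delta_A}Y_w(A)\big].
\end{equation}

\textit{Step 1: one term of the sum.} Translate $w$ to the origin. The systems $1[A,\tau]$ and $1[A_r,\tau]$ differ only on edges that meet $A\setminus A_r$. By Lemma \ref{lem:second},
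\[
|Y_0(A)-Y_0(A_r)|\leq CL^{-2}\min\{1,W_r\}.
\]
This also covers the factors $|e\cap A|$, which change only if a neighbor of $0$ lies in $A\setminus A_r$. By \eqref{eq:two} and dominated convergence in $\tau$, there is a bounded local function $\psi_r$ with $Y_0(A_r)=\psi_rm_0\dot m_0+o(L^{-2})$. Now use the Cauchy--Schwarz inequality, \eqref{eq:L2}, Lemma \ref{lem:loc} and \eqref{eq:dec2}. As $L,|x|,|y|,|x-y|\to\infty$, we get
\[
\Big|\bE^{0x,0y}\big[e^{2\Delta_A}\big(Y_0(A)-\nu(\psi_r)m_0\dot m_0\big)\big]\Big|\leq(\delta_r+o(1))L^{-2},
\]
with $\delta_r\to0$. As after \eqref{eq:cauchy}, $\nu(\psi_r)$ converges. Call its limit $\lambda/2$. It is nonnegative because $Y_0\geq0$. We have shown that
\[
\eta_{xy}(w):=\bE^{wx,wy}\big[e^{2\Delta_A}\big(2Y_w(A)-\lambda m_w\dot m_w\big)\big]
\]
satisfies $|\eta_{xy}(w)|\leq\varepsilon L^{-2}$ once $L$ and the three distances between $x,y,w$ exceed some $R=R(\varepsilon)$.

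\textit{Step 2: summation over $w$.} We always have $|\eta_{xy}(w)|\leq C\mu(w)^2$. So in the range just described, $|\eta_{xy}(w)|\leq C\sqrt\varepsilon L^{-1}\mu(w)$. By \eqref{eq:mu}, this range contributes at most $C\sqrt\varepsilon\,\Gamma_{xy}$ to $\sum_wG_{xw}G_{wy}|\eta_{xy}(w)|$. The points $w$ within distance $R$ of $x$ or $y$ contribute at most $C_RL^{-2}\Gamma_{xy}$. If $|x-y|\leq R$, the whole sum obeys this last bound, by \eqref{eq:conv}. Hence \eqref{eq:SY} and \eqref{eq:Q} give
\begin{equation}\label{eq:SQ}
\dot S_{xy}=\lambda\sum_wm_w\dot m_wQ_{xwy}+o(\Gamma_{xy}).
\end{equation}

\textit{Step 3: factorization.} By \eqref{eq:square}, $S_{xw}S_{wy}-Q_{xwy}=G_{xy}\bE^{xy,\emptyset}[e^{2\Delta_A}D_A(w)^2]$. Bound one factor $D_A(w)$ by Lemma \ref{lem:bounds} and use \eqref{eq:switch}. This gives
\begin{gather*}
0\leq\sum_wm_w\dot m_w(S_{xw}S_{wy}-Q_{xwy})\leq C\sum_a\Gamma_{xa}\mu(a)\Gamma_{ay}\,I(a),\\
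I(a):=\sum_w\mu(w)^2\Gamma_{aw}\bE^{ax,ay}\big[e^{2\Delta_A}D_A(w)\big].
\end{gather*}
Since $D_A(w)\leq m_w\leq CL^{-1}$, we also have $D_A(w)^2\leq CL^{-2}\sum_{b\in A}\Gamma_{bw}$. By the Cauchy--Schwarz inequality, \eqref{eq:L2}, \eqref{eq:hit} and \eqref{eq:conv}, the expectation in $I(a)$ is at most
\[
CL^{-1}\big(1+\operatorname{dist}(w,\{a,x,y\})\big)^{(4-d)/2}.
\]
So $I(a)\leq CL^{-1}(R^dL^{-2}+R^{(4-d)/2})$ for every $R\geq1$. That is, $I(a)=o(L^{-1})$ uniformly. By \eqref{eq:mu}, we may replace $Q_{xwy}$ by $S_{xw}S_{wy}$ in \eqref{eq:SQ}.
\end{proof}

\section{Proof of Theorems \ref{thm:tree} and \ref{thm:LG}}\label{sec:proofmain}
Two lemmas remain. The first integrates \eqref{eq:main}. Let $V$ be the operator of multiplication by $\frac{\lambda}{2}m^2$.

\begin{lemma}\label{lem:int}
Uniformly in $x,y\in\Z^d$, $h\in\cH_L$ and $t\in[0,t_0]$,
\begin{align}
S_{xy}&=G_{xy}+(GVS)_{xy}+o(\Gamma_{xy}),\label{eq:resolvent}\\
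m_x&=\Big(G\Big[th+\frac{\lambda}{6}m^3\Big]\Big)_x+o(\mu(x)).\label{eq:imag}
\end{align}
\end{lemma}
\begin{proof}
For a kernel $X$, let $\|X\|:=\sup_{x,y}|X_{xy}|/\Gamma_{xy}$. By \eqref{eq:mu}, the norms of $XVX'$ and $X\dot VX'$ are at most $C\|X\|\|X'\|$. Proposition \ref{prop:main} says that $\dot S=S\dot VS+E$ with $\|E\|=o(1)$. The kernel $X:=S-G-GVS$ vanishes at $t=0$, and
\[
\dot X=(1-GV)\dot S-G\dot VS=X\dot VS+(1-GV)E.
\]
Gr\"onwall's inequality gives $\|X\|=o(1)$, which is \eqref{eq:resolvent}. Applying \eqref{eq:resolvent} to $h$ gives $\dot m=Gh+\frac{\lambda}{2}G(m^2\dot m)+o(\mu)$. Integrate in $t$.
\end{proof}

\begin{lemma}\label{lem:pos}
The constant $\lambda$ is strictly positive.
\end{lemma}
\begin{proof}
Take $h=L^{-3}1_{B_L}$ and $t=t_0$. Let $\mathbf e$ be a unit coordinate vector, and for $w\in B_L$ let $e_w:=\{w,w+\mathbf e\}$. It is proved in Section 1 of \cite{Pan24} that
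\[
\bP^{0z,\mathbf ez'}[0\not\leftrightarrow\mathbf e]\geq c\qquad\text{whenever }|z|,|z'|,|z-z'|\geq C.
\]
By switching, $\langle\sigma_0\sigma_{\mathbf e};\sigma_z\sigma_{z'}\rangle$ is at least $G_{0z}G_{\mathbf ez'}$ times this probability. Keeping only the quadratic term of the positive series $H_{e_w}$, we get for large $L$
\[
H_{e_w}\geq\frac{t_0^2}{2}\sum_{z,z'}h_zh_{z'}\langle\sigma_w\sigma_{w+\mathbf e};\sigma_z\sigma_{z'}\rangle\geq cL^{-2}.
\]
Deleting the single edge $e_w$ therefore lowers $\Phi$ by
\[
\ln\Big(1+\frac{H_{e_w}\sinh\beta_c}{\cosh\beta_c-G_{0\mathbf e}\sinh\beta_c}\Big)\geq cL^{-2}.
\]

Sample $A$ from $\bP^{xy,\emptyset}$ with $x=0$ and $y=L\mathbf e$. Keep each point of $A\cap B_L$ independently with probability $p$, and call the resulting set $P$. Delete the edges $e_w$, $w\in P$, one at a time. Monotonicity and Lemma \ref{lem:second} give
\[
\Delta_A\geq cL^{-2}|P|-CL^{-2}\sum_{w,a\in P,\ w\neq a}\Gamma_{wa}.
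\]
By \eqref{eq:switch}, \eqref{eq:hit} and \eqref{eq:conv}, it follows that
\[
\bE^{xy,\emptyset}[\Delta_A]\geq(cp-Cp^2)L^{-2}\,\bE^{xy,\emptyset}|A\cap B_L|.
\]
By \eqref{eq:switch} and \eqref{eq:G}, $\bE^{xy,\emptyset}|A\cap B_L|\geq cL^2$. Fixing a small $p$ and using \eqref{eq:cluster}, we find $S_{xy}\geq(1+c)G_{xy}$ for all large $L$. If $\lambda$ were $0$, this would contradict \eqref{eq:resolvent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LG}]
For $h\in\cH_L$, consider $M_x(zh)$ on the domain
\[
\Omega:=\{|z|<2t_0\}\cup\{\operatorname{Re}z>0\}.
\]
In the disk, $M_x(ith)=im_x$. Since $m_x$ has nonnegative coefficients, Lemma \ref{lem:bounds} shows that $M_x(zh)$ is analytic there and bounded by $C\mu(x)$.

By the Lee--Yang theorem, a finite-volume partition function does not vanish when all fields have positive real part. Varying the field at $x$ shows that $\operatorname{Re}\langle\sigma_x\rangle\geq0$ for such fields. By Hurwitz's theorem, $M_x(zh)$ is therefore analytic with nonnegative real part for $\operatorname{Re}z>0$. On a compact subset of the half-plane, such a function is bounded by a constant times its modulus at $z=t_0$. Hence $|M_x(zh)|/\mu(x)$ is bounded on compact subsets of $\Omega$, uniformly in $L$, $h$ and $x$. By \eqref{eq:mu}, the same is true of the analytic functions
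\begin{equation}\label{eq:F}
F_{L,h,x}(z):=\frac{1}{\mu(x)}\Big(M(zh)-G\Big[zh-\frac{\lambda}{6}M(zh)^3\Big]\Big)_x.
\end{equation}
By \eqref{eq:imag}, they tend to $0$ on the segment $[0,it_0]$. Apply Vitali's theorem along arbitrary sequences of $h$ and $x$. It shows that $F_{L,h,x}\to0$ on compact subsets of $\Omega$, uniformly in $h$ and $x$. Taking $z=K$ gives \eqref{eq:LG}, with $\lambda>0$ by Lemma \ref{lem:pos}. Nonnegativity of $M_x$ is the Griffiths inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
For $h\in\cH_L$, the coefficient of $z^{2k-1}$ in $M_x(zh)$ is
\begin{equation}\label{eq:coef}
\frac{1}{(2k-1)!}\sum_{x_2,\dots,x_{2k}}u_{2k}(x,x_2,\dots,x_{2k})\prod_{j=2}^{2k}h_{x_j}.
\end{equation}
Let $\varphi$ be the formal power series that solves $\varphi=G[zh-\frac{\lambda}{6}\varphi^3]$. Splitting a tree at the internal vertex next to its first leaf shows that the coefficients of $\varphi_x$ are given by \eqref{eq:coef} with $(-\lambda)^{k-1}\cT_{2k}$ in place of $u_{2k}$.

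By the previous proof, each Taylor coefficient of \eqref{eq:F} at $z=0$ tends to $0$, uniformly in $h$ and $x$. Using $\Gamma\mu^3\leq C\mu$ and induction on $k$, we see that the coefficients of $z^{2k-1}$ in $M_x(zh)$ and in $\varphi_x$ are $O(\mu(x))$ and differ by $o(\mu(x))$. Multiply by $h_x$ and sum over $x$. Since $\sum_xh_x\mu(x)\leq CL^{d-4}$, this proves \eqref{eq:tree} when all the $f_j$ are equal to one function $L^3h:B_L\to[0,1]$.

The left side of \eqref{eq:tree} is a symmetric multilinear form in $f_1,\dots,f_{2k}$. By polarization, its value at nonnegative functions is a fixed linear combination of its diagonal values at the sums $\sum_{j\in I}f_j$, $I\subset\{1,\dots,2k\}$. Splitting each $f_j$ into its positive and negative parts gives the general case.
\end{proof}

\end{document}
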